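\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Int}{\mathsf{Int}}
\newcommand{\FLew}{\mathsf{FL}_{\mathrm{ew}}}
\newcommand{\Grz}{\mathsf{Grz}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\bx}{\Box^{+}}
\newcommand{\dm}{\Diamond^{+}}
\newcommand{\num}[1]{\underline{#1}}
\newcommand{\spi}{\mathsf{sp}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\wide}{\mathsf{wide}}
\newcommand{\step}{\mathsf{step}}
\newcommand{\Next}{\mathsf{Next}}
\newcommand{\Start}{\mathsf{Start}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\lra}{\leftrightarrow}
\renewcommand{\phi}{\varphi}

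\title{Intuitionistic expressibility and modal functional completeness:\\ Undecidability via reducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given finitely many formulas, regarded as connectives, one may ask whether a further formula can be built from them up to equivalence (expressibility) and whether every formula can (functional completeness). We prove that expressibility is undecidable in intuitionistic propositional logic, even for a fixed set of four connectives. This answers a question going back to Kuznetsov. The same connectives work for the full Lambek calculus with exchange and weakening. We also prove that functional completeness is undecidable in every classical modal logic contained in $\Grz$ or $\GL$, including $\mathsf{K}$, $\mathsf{K4}$, $\mathsf{S4}$ and monotone modal logic. Both proofs are phrased in the terminology of coalgebraic dynamic logic: a finite sequence of tests reduces to a template, and templates inherit safety from their connectives.
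\end{abstract}

\section*{Introduction}

Which formulas can be written using a given finite stock of connectives? For classical propositional logic, Post's classification \cite{Post41} gives a complete and effective answer. Kuznetsov \cite{Kuz65,Kuz71,Kuz75} began the corresponding study of non-classical logics, where a connective is given by an arbitrary formula. It centres on two decision problems for a logic $L$. The \emph{expressibility problem} asks whether a formula is equivalent in $L$ to a composition of given connectives. The \emph{functional completeness problem} asks whether this holds for every formula.

For intuitionistic logic $\Int$, functional completeness is decidable by work of Kuznetsov and Ratsa \cite{Kuz71,Rat71}. For the modal logic $\mathsf{S4}$, Ratsa proved that expressibility is undecidable \cite{Rat83}. To the best of our knowledge, the two complementary cases, expressibility in $\Int$ and functional completeness in $\mathsf{S4}$, have remained open. The same holds for functional completeness in the least normal modal logic $\mathsf{K}$.

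In this paper, we settle these problems, using terminology from dynamic logic. Hansen and Poiger \cite{HP25} call an operation \emph{reducible} if its effect is described by a \emph{template}, a finite composition of the available connectives and modalities. Tests and sequential composition are their basic examples, whereas iteration is not reducible. By induction on templates they show that reducible operations are \emph{safe} for bisimulation. These two mechanisms resemble the two directions of our undecidability proofs. One of our connectives performs a test, which checks a single instance of an axiom or a single step of a machine. If finitely many tests suffice, their composition gives a template for the target formula. Otherwise we find a relation for which all the connectives are safe and the target is not.

The paper makes three contributions. We
(i) turn derivability from an arbitrary intuitionistic axiom into reducibility to four connectives (Theorem~\ref{thm:derivability});
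(ii) conclude that expressibility is undecidable in $\Int$, and in every logic between $\FLew$ and $\Int$, for one fixed set of connectives (Theorem~\ref{thm:int});
(iii) construct from each counter machine four modal connectives that are functionally complete if the machine halts and cannot even express negation if it does not (Theorem~\ref{thm:modal}).
The construction in (iii) works simultaneously for all classical modal logics contained in the Grzegorczyk logic $\Grz$ or the provability logic $\GL$. In particular, functional completeness is undecidable for $\Grz$, although it is decidable for $\Int$, of which $\Grz$ is the largest modal companion.

\textbf{Related work.}
The closest earlier results are due to Ratsa. Besides \cite{Rat83}, he showed that no tabular logic has the same functionally complete sets as $\mathsf{S4}$ \cite{Rat82}. This excludes a criterion of Post's kind, but not an algorithm. Functional completeness in $\GL$ was studied by Ratsa and Rusu \cite{RR00}, and we make no claim of priority for that logic. A recent survey of the area is \cite{BCGM26}.

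Several ingredients are borrowed. The terminology follows \cite{HP25}, where a similar induction on templates and treatment of tests appear. The principle that compositions preserve relations is classical in clone theory \cite{Gei68}. The relation used in Section~\ref{sec:int} is the Heyting analogue of one that defines a Post class, and our replacement of a constant by a variable resembles a device of Lewis \cite{Lew79}. Result (ii) uses Shehtman's undecidable calculus \cite{She78}. Result (iii) needs only the halting problem. It represents machine configurations by points of a frame, as in the work of Isard \cite{Isa77} and Chagrov (see \cite[Chapter~16]{CZ97}), and it uses a width formula in the style of Fine \cite{Fin74}.

\section{Preliminaries}\label{sec:prelim}

We fix notation for intuitionistic and substructural logics (Subsection~\ref{sub:flew}), modal logics (Subsection~\ref{sub:modal}) and counter machines (Subsection~\ref{sub:machines}). Background can be found in \cite{CZ97,GJKO07}.

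\subsection{Intuitionistic and substructural logics}\label{sub:flew}

An \emph{$\FLew$-algebra} $\langle H,\wedge,\vee,\odot,\to,0,1\rangle$ is a bounded lattice together with a commutative monoid operation $\odot$ with unit $1$, such that $a\odot b\le c$ if and only if $a\le b\to c$. It follows that $\odot$ is monotone and that
\[
a\odot(a\to b)\le b,\qquad a\odot b\le a\wedge b .
\]
We write $\neg a$ for $a\to 0$. A \emph{logic over $\FLew$} is the set $L$ of formulas that always take the value $1$ in some class of $\FLew$-algebras. An \emph{$L$-algebra} is an $\FLew$-algebra validating $L$. The least such logic is denoted by $\FLew$.

Heyting algebras are the $\FLew$-algebras in which $\odot=\wedge$. We therefore regard $\Int$ and its extensions as logics over $\FLew$ in which $\odot$ is a second name for $\wedge$. An \emph{intuitionistic formula} is one built from variables by $\bot,\wedge,\vee,\to$. For such a formula $A$, the logic $\Int+A$ is generated by modus ponens from all substitution instances of $A$ and of the finitely many usual axioms of $\Int$.

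\begin{thm}[Shehtman \cite{She78}; see also {\cite[Chapter~16]{CZ97}}]\label{thm:shehtman}
There is an intuitionistic formula $A$ such that membership in $\Int+A$ is undecidable.
\end{thm}

\subsection{Modal logics}\label{sub:modal}

Modal formulas are built from variables by $\bot$, $\to$ and $\Box$. A \emph{classical modal logic} is a set $L$ of modal formulas that contains the propositional tautologies and is closed under modus ponens, substitution, and the rule leading from $\phi\lra\psi$ to $\Box\phi\lra\Box\psi$. All normal and all monotone modal logics are classical. An \emph{$L$-algebra} is a Boolean algebra with a unary operation $\Box$ that validates $L$. We abbreviate
\[
\bx\phi := \phi\wedge(\Box\top\to\Box\phi),\qquad \dm\phi:=\neg\bx\neg\phi .
\]
If $\phi\in L$, then $\Box\phi\lra\Box\top$ belongs to $L$, and hence so does $\bx\phi$.

Let $(W,\le)$ be a poset, and say that $t$ \emph{sees} $t'$ if $t\le t'$. The powerset of $W$ carries two modal algebras, in which $\Box$ is the box of $\le$ and of $<$, respectively. If $W$ has no infinite strictly ascending sequence, the first validates $\Grz$ and the second validates $\GL$. In both algebras,
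\[
\bx P=\{t\mid t\text{ sees only points of }P\},\qquad
\dm P=\{t\mid t\text{ sees a point of }P\}.
\]
In particular, $\bx P$ is always an upset.

\subsection{Counter machines}\label{sub:machines}

A \emph{two-counter machine} $M$ has states $0,\dots,K-1$, including a halting state $h$. Each state $i\ne h$ carries one instruction, of one of two kinds:
\begin{itemize}
\item add one to a specified counter and go to state $j$;
\item if a specified counter is positive, subtract one from it and go to state $j$, and otherwise go to state $k$.
\end{itemize}
A \emph{configuration} $(i,m,n)$ lists a state and the two counter values. The machine \emph{halts} if it reaches state $h$ from $(0,0,0)$. The set of halting machines is $\Sigma^0_1$-complete \cite{Min67}.

\section{Templates, reducibility and safety}\label{sec:templates}

Let $L$ be a logic over $\FLew$ or a classical modal logic. We write $\phi\equiv_L\psi$ if $\phi\lra\psi$ belongs to $L$. This relation is a congruence and is preserved by substitution. Equivalent formulas define the same operation on every $L$-algebra. A \emph{connective} is a formula $\gamma(p_1,\dots,p_n)$ together with a listing of its variables.

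\begin{defi}[\textsf{Templates \& Reducibility}]
Let $\Sigma$ be a set of connectives. The \emph{$\Sigma$-templates} are given by
\[
\tau ::= p \mid \gamma(\tau_1,\dots,\tau_n),
\]
where $p$ is a variable and $\gamma\in\Sigma$. A formula $\phi$ is \emph{reducible to $\Sigma$ in $L$} if $\phi\equiv_L\tau$ for some $\Sigma$-template $\tau$. The set $\Sigma$ is \emph{functionally complete in $L$} if every formula is reducible to it.
\end{defi}

\begin{rem}[\textsf{Kuznetsov's definition}]
Kuznetsov calls $\phi$ \emph{expressible} via $\Sigma$ if it can be obtained from variables and members of $\Sigma$ by substituting one formula already obtained into another and by passing to equivalent formulas. Reducible formulas are closed under both steps, and every template can be built by them. Expressibility and reducibility therefore coincide. \hfill$\blacksquare$
\end{rem}

To show that no template exists, we use the following notion.

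\begin{defi}[\textsf{Safety}]
Let $\alg H$ be an $L$-algebra and let $R\subseteq H^k$ be non-empty. A formula $\phi(p_1,\dots,p_n)$ is \emph{safe for $R$} if its value in the power $\alg H^k$ lies in $R$ whenever the values of $p_1,\dots,p_n$ do.
\end{defi}

\begin{prop}\label{prop:safe}
If every member of $\Sigma$ is safe for $R$, then so is every formula that is reducible to $\Sigma$ in $L$.
\end{prop}

\begin{proof}
Let $\phi\equiv_L\tau$ and assign elements of $R$ to the variables of $\phi$. Since $R\neq\varnothing$, we may also assign elements of $R$ to any further variables of $\tau$. By induction, every subtemplate of $\tau$ has its value in $R$. As $\alg H^k$ is an $L$-algebra, $\phi$ has the same value as $\tau$.
\end{proof}

\begin{exa}[\textsf{Tests}]
In many-valued dynamic logic, tests and composition have the reduction axioms $\langle\theta?\rangle\phi\lra\theta\odot\phi$ and $\langle\alpha;\beta\rangle\phi\lra\langle\alpha\rangle\langle\beta\rangle\phi$, see \cite{HP25}. The connective $p\odot\theta(\vec q)$ can thus be read as a test of $\theta$. Nesting it gives the templates
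\[
p\odot\theta(\vec\tau_1)\odot\dots\odot\theta(\vec\tau_n),
\]
which test finitely many instances of $\theta$ in sequence. On an algebra that validates $\theta$, the connective is a projection, so it is safe for every relation. \hfill$\blacksquare$
\end{exa}

\section{Expressibility in intuitionistic logic}\label{sec:int}

Fix an intuitionistic formula $A$. We define four connectives (Subsection~\ref{sub:intconn}) and show that reducibility to them captures derivability from $A$ (Subsection~\ref{sub:intmain}). Two variables $w$ and $y$ are reserved, and do not occur in the intuitionistic formulas that we translate.

\subsection{The connectives}\label{sub:intconn}

The connectives $\bot$ and $\wedge$ will not be available. We imitate them by letting $w$ stand in for $\bot$.

\begin{defi}[\textsf{Translation}]
For intuitionistic formulas, put $\widehat p:=p$ for variables, and
\begin{align*}
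\widehat{\bot}&:=w, &
\widehat{\phi\wedge\psi}&:=w\vee(\widehat\phi\wedge\widehat\psi),\\
\widehat{\phi\to\psi}&:=\widehat\phi\to\widehat\psi, &
\widehat{\phi\vee\psi}&:=\widehat\phi\vee(\widehat\psi\wedge\widehat\psi).
\end{align*}
\end{defi}

Let $A_1,\dots,A_m$ list $A$ and the axioms of $\Int$, written in the variables $\vec q=(q_1,\dots,q_n)$ with $n\ge2$. Define
\[
\theta(w,\vec q):=\bigwedge_{j=1}^m(\neg w\to\widehat{A_j})\ \wedge\
\Big(\big(\neg w\to(q_1\to q_2)\big)\to\big((\neg w\to q_1)\to(\neg w\to q_2)\big)\Big).
\]

\begin{defi}[\textsf{The set $\Sigma_A$}]
The set $\Sigma_A$ consists of the connectives
\[
p\to q,\qquad \neg p\to q,\qquad p\vee(q\wedge r),\qquad p\odot\theta(w,\vec q).
\]
The \emph{target} associated with an intuitionistic formula $B$ is
\[
t_B:=y\wedge(\neg w\to\widehat B).
\]
\end{defi}

Every $\widehat\psi$ is a $\Sigma_A$-template, built from the first and third connectives. Moreover, the translation commutes with substitution: the translation of $A_j(\psi_1,\dots,\psi_n)$ results from $\widehat{A_j}$ by substituting $\widehat{\psi_i}$ for $q_i$.

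\begin{lem}\label{lem:theta}
Let $\alg H$ be a Heyting algebra. If $w$ has the value $0$, then $\widehat\psi$ and $\psi$ have the same value. If $\alg H$ validates $A$, then it validates $\theta$.
\end{lem}

\begin{proof}
The first statement follows by induction on $\psi$. For the second, fix any valuation. In the quotient of $\alg H$ by the filter generated by $\neg w$, we have $w=0$ and hence $\widehat{A_j}=A_j=1$. This means that $\neg w\le\widehat{A_j}$ in $\alg H$. The last conjunct of $\theta$ is a theorem of $\Int$.
\end{proof}

\subsection{Derivations as templates}\label{sub:intmain}

By an \emph{instance} of $\theta$ we mean a formula $\theta(w,\vec\tau)$, where $\vec\tau$ consists of $\Sigma_A$-templates. A derivation yields a finite sequence of tests as follows.

\begin{lem}\label{lem:derivation}
If $B\in\Int+A$, there is a finite $\odot$-product $\Pi$ of instances of $\theta$ such that $\Pi\le\neg w\to\widehat B$ holds in every $\FLew$-algebra.
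\end{lem}

\begin{proof}
We use induction on a derivation of $B$, which we may assume does not mention $w$ or $y$. If $B=A_j(\psi_1,\dots,\psi_n)$, then $\neg w\to\widehat B$ is a conjunct of the instance $\theta(w,\widehat{\psi_1},\dots,\widehat{\psi_n})$.

Suppose that $B$ follows by modus ponens from $C\to B$ and $C$. The inductive hypothesis provides products with
\[
\Pi_1\le\neg w\to(\widehat C\to\widehat B)\qquad\text{and}\qquad \Pi_2\le\neg w\to\widehat C .
\]
Let $\theta'$ be an instance with $\widehat C$ in place of $q_1$ and $\widehat B$ in place of $q_2$. Its last conjunct gives
\[
\theta'\odot\Pi_1\le(\neg w\to\widehat C)\to(\neg w\to\widehat B).
\]
Hence $\theta'\odot\Pi_1\odot\Pi_2\le\neg w\to\widehat B$.
\end{proof}

\begin{thm}\label{thm:derivability}
Let $L$ be a logic with $\FLew\subseteq L\subseteq\Int+A$. For every intuitionistic formula $B$,
\[
t_B\text{ is reducible to }\Sigma_A\text{ in }L\quad\Longleftrightarrow\quad B\in\Int+A .
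\]
\end{thm}

\begin{proof}
`$\Leftarrow$': Take $\Pi=\theta_1\odot\dots\odot\theta_k$ as in Lemma~\ref{lem:derivation}. Applying the fourth connective $k$ times to $y$ gives the template
\[
\tau:=(\cdots(y\odot\theta_1)\odot\cdots)\odot\theta_k .
\]
In every $\FLew$-algebra we have $\tau\le y\wedge\Pi\le t_B$, and therefore
\[
t_B=\tau\vee\big(y\wedge(\neg w\to\widehat B)\big).
\]
The right-hand side is a template. It applies the third connective to $\tau$, $y$ and $\neg w\to\widehat B$, and the last of these is the second connective applied to $w$ and $\widehat B$.

`$\Rightarrow$': Suppose that $B\notin\Int+A$. Choose a Heyting algebra $\alg H$ validating $A$ and a valuation $e$ with $e(B)\ne1$. Then $\alg H$ is an $L$-algebra in which $0\ne1$. Put
\[
R:=\{(a,b)\in H^2\mid a=1\text{ or }b=1\}.
\]
Each member of $\Sigma_A$ has an argument whose being $1$ forces the result to be $1$. This argument is $q$ for the first two connectives and $p$ for the last two, where we use Lemma~\ref{lem:theta} for the fourth. All four connectives are therefore safe for $R$.

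Now assign $(1,0)$ to $y$, assign $(0,1)$ to $w$, and assign $(e(p),1)$ to each variable $p$ of $B$. All these pairs lie in $R$. By Lemma~\ref{lem:theta}, the value of $t_B$ is $(e(B),0)$, which does not. By Proposition~\ref{prop:safe}, $t_B$ is not reducible to $\Sigma_A$.
\end{proof}

Taking $A$ from Theorem~\ref{thm:shehtman}, we obtain the answer to Kuznetsov's question.

\begin{thm}\label{thm:int}
There is a fixed set $\Sigma$ of four connectives such that it is undecidable whether a given formula is expressible via $\Sigma$ in intuitionistic propositional logic. The same set works for every logic between $\FLew$ and $\Int$.
\end{thm}

\begin{proof}
The map $B\mapsto t_B$ is computable. By Theorem~\ref{thm:derivability}, it is a many-one reduction of $\Int+A$ to the set of formulas reducible to $\Sigma_A$.
\end{proof}

\begin{cor}
It is undecidable whether two finite sets of connectives express the same formulas in $\Int$. Moreover, for the set $\Sigma$ above, no computable function of $\phi$ bounds the size of a smallest template for each expressible $\phi$.
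\end{cor}

\begin{proof}
For the first claim, compare $\Sigma_A$ with $\Sigma_A\cup\{t_B\}$. For the second, there are finitely many templates of each size, up to renaming the variables that do not occur in $\phi$. Since $\Int$ is decidable, a computable bound would decide expressibility.
\end{proof}

\section{Functional completeness in modal logics}\label{sec:modal}

The connectives $\Sigma_A$ are not functionally complete as long as $\Int+A$ is consistent, because they are safe for a relation that conjunction does not preserve. For functional completeness we need connectives that yield everything once a machine halts.

We start from a formula $f$ that generates all formulas, and supply only a damaged version of it, which is forced to be true wherever a condition $\rho$ holds. A test connective repairs the damage at those points where a step of the machine is represented incorrectly. We define the connectives in Subsection~\ref{sub:modconn}. The halting and non-halting cases are treated in Subsections~\ref{sub:halting} and~\ref{sub:nonhalting}.

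\subsection{The connectives}\label{sub:modconn}

Fix a machine $M$ with states $0,\dots,K-1$. The formulas below contain a distinguished variable $x$, which we suppress. We write $\phi[\psi]$ for the result of substituting $\psi$ for $x$ in $\phi$. Similarly, $\phi[P]$ is the value of $\phi$ when $x$ denotes the set $P$. Define a successor and numerals by
\[
s(a):=\bx(x\vee\bx a)\vee\bx(\neg x\vee\bx a),\qquad
\num0:=\bot,\qquad \num{n+1}:=s(\num n),
\]
and put
\begin{align*}
\spi&:=\bx\dm x,\\
\lev(a)&:=\dm(\spi\wedge\neg\bx a)\wedge\bx(\spi\to s(a)),\\
U(a)&:=\neg\spi\wedge\lev(a)\wedge x,\\
V(a)&:=\neg\spi\wedge\lev(a)\wedge\neg\dm(\neg\spi\wedge x),\\
\wide&:=\bigwedge_{j<5}\dm\Big(U(\num j)\wedge\bigwedge_{k<5,\,k\ne j}\neg\dm U(\num k)\Big),\\
C_i(a,b)&:=\dm\big(\neg\wide\wedge\dm U(\num i)\wedge\dm U(s^K(a))\wedge\dm V(s^K(b))\big),\\
\rho&:=\wide\wedge C_0(\bot,\bot).
\end{align*}
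Here $s^K$ is the $K$-fold application of $s$. The formula $C_i(\num m,\num n)$ is meant to say that the configuration $(i,m,n)$ is represented. The meaning of the other formulas is given by Lemma~\ref{lem:X}.

Let $\step(a,b)$ be the conjunction of $\neg C_h(a,b)$ and the following formulas, taken over the instructions of all states $i\ne h$:
\[
\begin{array}{lll}
\text{add to counter 1:} & C_i(a,b)\to C_j(s(a),b), &\\
\text{add to counter 2:} & C_i(a,b)\to C_j(a,s(b)), &\\
\text{subtract from counter 1:} & C_i(s(a),b)\to C_j(a,b), & C_i(\bot,b)\to C_k(\bot,b),\\
\text{subtract from counter 2:} & C_i(a,s(b))\to C_j(a,b), & C_i(a,\bot)\to C_k(a,\bot).
\end{array}
\]
Finally, for $\vec p=(p_1,p_2,p_3,p_4)$, let
\[
f(\vec p):=(p_1\to p_2)\wedge(p_3\to\Box p_4).
\]

\begin{defi}[\textsf{The set $\Sigma_M$}]
The set $\Sigma_M$ consists of $\bot$ and the connectives
\begin{align*}
\Next(\vec p,a)&:=s(a)[f],\\
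\Start(\vec p)&:=f\vee\rho[f],\\
\Test(\vec p,y,a,b)&:=f\vee\Big(\rho[f]\wedge\big(G\to(y\wedge\step(a,b)[f])\big)\Big),
\end{align*}
where the \emph{guard} is $G:=\bx\big(\rho[f]\vee(y\lra f)\big)$.
\end{defi}

The argument $y$ carries the outcome of the earlier tests. The guard checks that $y$ differs from $f$ only where $\rho[f]$ holds.

\subsection{Halting runs as templates}\label{sub:halting}

This direction is syntactic and makes no assumption on the logic.

\begin{prop}\label{prop:halting}
If $M$ halts, then $\Sigma_M$ is functionally complete in every classical modal logic $L$.
\end{prop}

\begin{proof}
Let $(i_t,m_t,n_t)_{t\le T}$ be the halting run, and write $D_t:=C_{i_t}(\num{m_t},\num{n_t})$. For each $t<T$ there are numerals $a_t,b_t$ such that $D_t\to D_{t+1}$ is a conjunct of $\step(a_t,b_t)$. Indeed, take the numerals of the current counter values, lowering one of them by one if the step subtracts from that counter. With $a_T:=\num{m_T}$ and $b_T:=\num{n_T}$, the formula $\neg D_T$ is a conjunct of $\step(a_T,b_T)$. Put
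\[
\Theta_t:=\bigwedge_{u<t}\step(a_u,b_u).
\]
Since $D_0$ is a conjunct of $\rho$, the formula $\neg(\rho\wedge\Theta_{T+1})$ is a propositional tautology.

Every $\num n[f]$ is a $\Sigma_M$-template, since $\num0[f]=\bot$ and $\num{n+1}[f]=\Next(\vec p,\num n[f])$. We can therefore define templates
\[
\tau_0:=\Start(\vec p),\qquad \tau_{t+1}:=\Test(\vec p,\tau_t,a_t[f],b_t[f]).
\]
We claim that, for all $t\le T+1$,
\begin{equation}\label{eq:stage}
\tau_t\equiv_L f\vee(\rho\wedge\Theta_t)[f].
\end{equation}
For $t=0$ this is the definition of $\Start$. Assume \eqref{eq:stage} for some $t\le T$. Then $\rho[f]\vee(\tau_t\lra f)$ belongs to $L$, and hence so does the guard of $\tau_{t+1}$. Consequently,
\[
\tau_{t+1}\equiv_L f\vee\big(\rho[f]\wedge\tau_t\wedge\step(a_t,b_t)[f]\big)
\equiv_L f\vee(\rho\wedge\Theta_{t+1})[f],
\]
which proves the claim.

For $t=T+1$, equation \eqref{eq:stage} gives $\tau_{T+1}\equiv_L f$. Thus $f$ and $\bot$ are reducible to $\Sigma_M$. So are $p\to q\equiv_L f(p,q,\bot,\bot)$ and $\Box p\equiv_L f(\bot,\bot,\bot\to\bot,p)$, and hence so is every formula.
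\end{proof}

\subsection{Safety for non-halting machines}\label{sub:nonhalting}

Throughout this subsection we assume that $M$ does not halt. Let $\Gamma$ be the set of configurations reachable from $(0,0,0)$.

\begin{defi}[\textsf{The poset $W_M$}]
The poset $W_M$ has pairwise distinct points $r$, $z$, $c_k$, $u_k$, $v_k$ for $k\in\mathbb N$, and $e_\gamma$ for $\gamma\in\Gamma$. Its order is generated by the following relations:
\begin{itemize}
\item $c_{k+1}<c_k$ (the points $c_k$ form the \emph{spine});
\item each of $u_k$ and $v_k$ lies below $c_k$ and below $z$;
\item $e_{(i,m,n)}$ lies below $u_i$, $u_{K+m}$ and $v_{K+n}$;
\item the \emph{root} $r$ lies below all other points.
\end{itemize}
We put $X:=\{c_k\mid k\text{ even}\}\cup\{u_k\mid k\in\mathbb N\}$.
\end{defi}

Every point other than $r$ sees only finitely many points. Hence $W_M$ has no infinite strictly ascending sequence, and its two modal algebras validate $\Grz$ and $\GL$, respectively. Everything below holds in both algebras.

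For $a\subseteq W_M$, let $|a|$ be the least $k$ with $c_k\notin a$, and let $|a|=\infty$ if there is no such $k$. We use the convention $\infty+1=\infty$. The next lemma allows arbitrary sets as counter values. This matters because a connective has no control over its arguments.

\begin{lem}\label{lem:X}
Let $x$ denote $X$, and let $a,b\subseteq W_M$ be arbitrary.
\begin{enumerate}
\item The formula $\spi$ defines the spine.
\item We have $|s(a)|=|a|+1$. In particular, $|\num n|=n$.
\item If $|a|=k$ is finite, then $U(a)=\{u_k\}$ and $V(a)=\{v_k\}$. If $|a|=\infty$, both sets are empty.
\item We have $\wide=\{r\}$.
\item For every state $i$, we have $r\in C_i(a,b)$ if and only if $(i,|a|,|b|)\in\Gamma$.
\item We have $r\in\rho$ and $r\in\step(a,b)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A spine point sees only spine points, and each of these sees $c_0\in X$. Every other point sees $z$, which sees no point of $X$.

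(2) We have $c_j\in\bx a$ if and only if $j<|a|$. So $c_k\in s(a)$ if and only if the points $c_j$ with $|a|\le j\le k$ lie all inside or all outside $X$. Membership in $X$ alternates along the spine, so this holds exactly when $k\le|a|$.

(3) By (1) and the proof of (2), a point satisfies $\lev(a)$ if and only if it sees some $c_j$ with $j\ge|a|$ and sees no $c_j$ with $j>|a|$. This is impossible if $|a|=\infty$. If $|a|=k$ is finite, it says that $k$ is the largest index of a spine point seen. That excludes $r$, which sees the whole spine, and $z$, which sees none of it. Outside the spine, $\lev(a)$ therefore holds at $u_k$, at $v_k$, and otherwise only at points $e_\gamma$. Among these points only $u_k$ lies in $X$. Also, $\neg\spi\wedge x$ defines $\{u_j\mid j\in\mathbb N\}$, and among these points only $v_k$ sees no $u_j$.

(4) By (3), and since the points $u_j$ are pairwise incomparable, $\wide$ holds exactly at the points that see $u_0,\dots,u_4$. A point other than $r$ sees at most two of the points $u_j$.

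(5) If $|a|$ or $|b|$ is infinite, both sides are false. Otherwise, by (2)--(4), the left side says that some point other than $r$ sees $u_i$, $u_{K+|a|}$ and $v_{K+|b|}$. Such a point sees two different points $u_j$, so it is some $e_{(i',m,n)}$. Since $i,i'<K$, it sees the three required points exactly when $(i',m,n)=(i,|a|,|b|)$.

(6) The first claim follows from (4), (5) and $(0,0,0)\in\Gamma$. By (2) and (5), the implications in $\step(a,b)$ hold at $r$ because $\Gamma$ is closed under the instructions of $M$. The conjunct $\neg C_h(a,b)$ holds at $r$ because $M$ does not halt.
\end{proof}

The connectives may substitute other sets for $x$, and then the formulas need not describe the machine at all. We need only two facts about this situation.

\begin{lem}\label{lem:arbitrary}
For every $P\subseteq W_M$ we have $\rho[P]\subseteq\{r\}$. If $P$ is an upset, then $\rho[P]=\varnothing$.
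\end{lem}

\begin{proof}
Let $t\in\wide[P]$. Then $t$ sees points $t_0,\dots,t_4$ such that $t_j\in U(\num j)[P]$ and $t_j$ sees no point of $U(\num k)[P]$ for $k\ne j$. These five points are distinct and pairwise incomparable.

On the other hand, the points seen by any $t\ne r$ can be covered by four chains. For $t=e_{(i,m,n)}$, take the spine, $\{t,u_i,z\}$, $\{u_{K+m}\}$ and $\{v_{K+n}\}$. For the remaining points two chains suffice. Hence $t=r$.

If $P$ is an upset, then $P\subseteq\bx\dm P=\spi[P]$. So every $U(\num j)[P]$ is empty, and so are $\wide[P]$ and $\rho[P]$.
\end{proof}

We can now describe the sets that the tests fail to repair.

\begin{defi}[\textsf{Blocked sets}]
A set $P\subseteq W_M$ is \emph{blocked} if
\[
r\notin P,\qquad r\in\rho[P],\qquad\text{and}\qquad r\in\step(a,b)[P]\ \text{ for all }a,b\subseteq W_M .
\]
Let $R$ be the collection of all subsets of $W_M$ that are not blocked, regarded as a unary relation.
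\end{defi}

\begin{prop}\label{prop:nonhalting}
Every member of $\Sigma_M$ is safe for $R$, and negation is not.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:X}(6), the set $X$ is blocked. Its complement contains $r$ and so belongs to $R$. Thus $R$ is non-empty and negation is not safe for it.

The values of $\bot$ and $\Next$ are upsets, so they belong to $R$ by Lemma~\ref{lem:arbitrary}. For the other two connectives, fix arguments from $R$, and let $P$ be the resulting value of $f$.

The value of $\Start$ is $P\cup\rho[P]$. If $r\in\rho[P]$, this set contains $r$ and is not blocked. Otherwise $\rho[P]=\varnothing$ by Lemma~\ref{lem:arbitrary}. The value is then $P$, which is not blocked because $r\notin\rho[P]$.

Let $Q$ be the value of $\Test$, and suppose that $Q$ is blocked. By Lemma~\ref{lem:arbitrary} we have $P\subseteq Q\subseteq P\cup\{r\}$. Since $r\notin Q$, it follows that $Q=P$. So $P$ is blocked, which gives $\rho[P]=\{r\}$ and $r\in\step(a,b)[P]$.

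By the definition of $\Test$, the root can then lie outside $Q$ only if $r\in G$ and $r\notin y$. The root sees every point, so $r\in G$ means that $y$ and $P$ agree outside $\rho[P]=\{r\}$. They also agree at $r$, since neither contains it. Hence $y=P$ is blocked, which contradicts the choice of $y$ from $R$.
\end{proof}

Combining the two cases gives the main result of this section.

\begin{thm}\label{thm:modal}
Let $L$ be a classical modal logic with $L\subseteq\Grz$ or $L\subseteq\GL$. For every two-counter machine $M$, the following are equivalent.
\begin{enumerate}
\item $M$ halts.
\item $\Sigma_M$ is functionally complete in $L$.
\item $\neg p$ is reducible to $\Sigma_M$ in $L$.
\end{enumerate}
Consequently, functional completeness in $L$ and expressibility of negation in $L$ are undecidable, even for sets of four connectives. If $L$ is recursively enumerable, both problems are $\Sigma^0_1$-complete.
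\end{thm}

\begin{proof}
Proposition~\ref{prop:halting} shows that (1) implies (2), and (2) clearly implies (3). If $M$ does not halt, then one of the two modal algebras on $W_M$ is an $L$-algebra. Propositions~\ref{prop:safe} and~\ref{prop:nonhalting} then refute (3).

The set $\Sigma_M$ is computable from $M$, so both problems are $\Sigma^0_1$-hard. A set is functionally complete exactly when $\bot$, $p\to q$ and $\Box p$ are reducible to it. If $L$ is recursively enumerable, one can search for the required templates together with proofs of their equivalence.
\end{proof}

\subsection{Applications}

We record the main instances of Theorem~\ref{thm:modal}.

\begin{exa}[\textsf{Normal modal logics}]
The logics $\mathsf K$, $\mathsf D$, $\mathsf T$, $\mathsf{K4}$, $\mathsf{S4}$, $\mathsf{S4.1}$ and $\Grz$ are all contained in $\Grz$. Functional completeness is therefore $\Sigma^0_1$-complete in each of them, as it is in $\GL$. For $\mathsf{S4}$, this strengthens the undecidability of expressibility \cite{Rat83}, since the formula to be expressed can be fixed as $\neg p$. \hfill$\blacksquare$
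\end{exa}

\begin{exa}[\textsf{Neighbourhood logics}]
The least classical modal logic $\mathsf E$ and the monotone logic $\mathsf M$, which underlies game logic, are contained in $\mathsf K$. Functional completeness is $\Sigma^0_1$-complete in both. \hfill$\blacksquare$
\end{exa}

\section{Concluding remarks and future research}

We have shown that the existence of a template is undecidable in intuitionistic logic, and that the existence of templates for all formulas is undecidable in the basic modal logics. In both settings a finite derivation or run becomes a finite sequence of tests, and the absence of one is witnessed by a relation for which the connectives are safe.

Our results do not classify all modal logics. If $L$ is locally tabular, then functional completeness is decidable. Indeed, the free $L$-algebra on two generators is then finite, and one can compute the subset that the given connectives produce from the generators. The logics $\mathsf{S4.2}$ and $\mathsf{S4.3}$ are covered neither by this observation nor by Theorem~\ref{thm:modal}, whose proof uses posets with two maximal points and unbounded width. We leave these cases open.

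For extensions of $\Int$, Theorem~\ref{thm:derivability} applies to every logic contained in an undecidable finitely axiomatised one. It would be interesting to know whether expressibility is undecidable in every extension that is not locally tabular. Among many-valued logics, infinite-valued \L ukasiewicz logic is a natural next case. It does not lie below any consistent extension of $\Int$ other than classical logic, so it would require a different source of undecidability.

\end{document}
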